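\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Counting Increasing Subsequences]
{Counting Increasing Subsequences and the Tracy--Widom Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z_{n,k}$ be the number of increasing subsequences of length $k$ in a uniformly random permutation of $n$ letters. We show that the link between random matrices and the longest increasing subsequence extends to this count. When $k$ is of order $n^{2/5}$, the ratio $Z_{n,k}/\E Z_{n,k}$ converges in law to the solution of the stochastic heat equation. When $n^{2/5}\ll k\le n^{11/26-\eps}$, the fluctuations of $\log Z_{n,k}$ follow the GUE Tracy--Widom law. Throughout the range $n^{2/5}\ll k\ll n^{1/2}$, the count is typically smaller than its mean by a factor $\exp(-(1+o(1))k^5/48n^2)$. In particular, the law of large numbers for $Z_{n,k}$ holds exactly when $k=o(n^{2/5})$, which answers a question of Pinsky.
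\end{abstract}

\maketitle

\section{Introduction}

\subsection{The number of increasing subsequences}
Let $\sigma$ be a uniformly random element of the symmetric group $S(n)$, and let $Z_{n,k}$ be the number of index sets $i_1<\dots<i_k$ on which $\sigma$ is increasing. Each index set qualifies with probability $1/k!$, so
\begin{equation}
\E Z_{n,k}=\frac{1}{k!}\binom{n}{k}.
\end{equation}
We study the normalized count
\begin{equation}
W_{n,k}:=\frac{Z_{n,k}}{\E Z_{n,k}}
\end{equation}
as $n\to\infty$, with $k=k(n)$ between $1$ and $n$.

Pinsky \cite{pinsky1} proved that $W_{n,k}\to1$ in probability when $k=o(n^{2/5})$. He then showed \cite{pinsky2} that this law of large numbers fails when $\limsup k/n^{4/9}=\infty$, and raised the problem of the critical exponent, which his results confine to $[2/5,4/9]$ if it exists. Lifschitz and Pittel \cite{l-p} had earlier shown that $n^{-1/2}\log\sum_kZ_{n,k}$ converges in probability to a constant in $[2\log 2,2]$, where $2$ is the value suggested by the mean. Second moments in the range $k\asymp\sqrt n$ were studied by Hossein and Starr \cite{h-s}. We know of no earlier limit law for $Z_{n,k}$ beyond the range of the law of large numbers.

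\subsection{The continuum directed polymer}
Let $p_s(u)=(2\pi s)^{-1/2}e^{-u^2/2s}$, and let $\zeta$ be white noise on the $(s,u)$-plane. For $s<s'$, put
\begin{equation}
\label{continuum}
\W(s,u;s',u'):=\sum_{j\ge0}\ \int\limits_{s<s_1<\dots<s_j<s'}
\frac{\prod_{i=0}^{j}p_{s_{i+1}-s_i}(u_{i+1}-u_i)}{p_{s'-s}(u'-u)}
\prod_{i=1}^j\zeta(ds_i\,du_i),
\end{equation}
where $(s_0,u_0)=(s,u)$ and $(s_{j+1},u_{j+1})=(s',u')$. Then $\mathcal Z=p_{s'-s}(u'-u)\W$ is the fundamental solution of the stochastic heat equation $\partial_s\mathcal Z=\frac12\partial_u^2\mathcal Z+\zeta\mathcal Z$, and $\log\mathcal Z$ solves the KPZ equation. We abbreviate
\begin{equation}
\W(t):=\W(0,0;t,0),\qquad \chi_t:=\frac{\log\W(t)+t/24}{(t/2)^{1/3}}.
\end{equation}
The variable $\W(t)$ has mean one and positive variance. We use three known facts.

\begin{enumerate}
\item[(P1)] \cite{a-j-r-s} The field $\W$ has a positive continuous version, for which $\mathcal Z$ satisfies the Chapman--Kolmogorov identity. Its law is invariant under translations and under the shears $(s,u)\mapsto(s,u+vs)$. For each $\alpha<1/2$ it is $\alpha$-H\"older for the distance $|ds|^{1/2}+|du|$ on compact subsets of $\{s<s'\}$, and the H\"older constant has moments of all orders.
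\item[(P2)] \cite{a-c-q} As $t\to\infty$, $\chi_t$ converges in law to the GUE Tracy--Widom distribution $F_2$.
\item[(P3)] \cite{c-g1}, \cite{c-g2} For each $t_0>0$ there are $C,c>0$ such that $\P(|\chi_t|\ge r)\le Ce^{-cr^{3/2}}$ for all $t\ge t_0$ and $r\ge0$.
\end{enumerate}

\subsection{Main result}
The behaviour of $W_{n,k}$ is governed by the parameter
\begin{equation}
t=t(n,k):=\frac{k^5}{2n^2}.
\end{equation}

\begin{theorem}
\label{main}
\begin{enumerate}
\item[(i)] If $t\to t_0\in(0,\infty)$, then $W_{n,k}$ converges in law to $\W(t_0)$.
\item[(ii)] If $t\to\infty$ and $k\le n^{11/26-\eps}$ for some fixed $\eps>0$, then for every real $r$,
\begin{equation}
\P\bigg(\log Z_{n,k}\le\log\E Z_{n,k}-\frac{k^5}{48n^2}
+r\Big(\frac{k^5}{4n^2}\Big)^{1/3}\bigg)\longrightarrow F_2(r).
\end{equation}
\end{enumerate}
\end{theorem}

The leading term in (ii) remains correct for all $k=o(\sqrt n)$.

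\begin{theorem}
\label{secondary}
\begin{enumerate}
\item[(i)] If $t\to\infty$ and $k=o(\sqrt n)$, then
\begin{equation}
\frac{n^2}{k^5}\log W_{n,k}\longrightarrow-\frac1{48}\qquad\text{in probability.}
\end{equation}
\item[(ii)] For every $x>0$ there is $c>0$ such that $\P(W_{n,k}>e^{-ck})\le e^{-ck}$ for all large $n$ and all $x\sqrt n\le k\le n$.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{threshold}
We have $W_{n,k}\to1$ in probability if and only if $k/n^{2/5}\to0$, and $W_{n,k}\to0$ in probability if and only if $k/n^{2/5}\to\infty$. Moreover, the Lifschitz--Pittel constant is strictly less than $2$.
\end{corollary}

{\it Remark:} The limit in Theorem \ref{main}(i) is itself a random matrix quantity. If $a_1>a_2>\cdots$ is the Airy point process, the edge limit of the GUE spectrum, then \cite{a-c-q}, \cite{b-g}
\begin{equation}
\E\exp\Big(-\frac{w\,e^{t/24}\,\W(t)}{\sqrt{2\pi t}}\Big)
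=\E\prod_{i\ge1}\frac{1}{1+w\,e^{(t/2)^{1/3}a_i}},\qquad w\ge0.
\end{equation}
The exponent $11/26$ in (ii) comes from our error estimate. We expect Tracy--Widom fluctuations for all $n^{2/5}\ll k\ll n^{1/2}$, perhaps with further terms in the centering, but we do not prove this.

\subsection{Connection with the increasing subsequence problem}
The length of the longest increasing subsequence is the largest $k$ with $Z_{n,k}>0$. Its distribution is encoded by a Toeplitz determinant of Bessel functions \cite{gessel}, or equivalently by an integral over the unitary group \cite{rains}. From this formula Baik, Deift and Johansson \cite{b-d-j} derived the limit law $F_2$. The finer results that followed, such as Bornemann's expansions \cite{bornemann} and Li's proof of log-concavity \cite{li}, also rest on exact formulas or on Young tableaux.

Novak \cite{novak} asked whether the relation between random matrices and combinatorics survives a deformation of the unitary ensemble. He showed that it does, with truncated unitary matrices on one side and vicious walkers on the other. Here we deform the combinatorial side, by counting increasing subsequences instead of maximizing their length. No determinantal formula is known for the distribution of $Z_{n,k}$, and Theorem \ref{main} shows that the random matrix law appears nonetheless.

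We regard $Z_{n,k}$ as the partition function of a directed polymer. Convergence of weakly disordered polymers to $\W(t)$ through chaos expansions is due to Alberts, Khanin and Quastel \cite{a-k-q}; see also \cite{c-s-z} and, for a Poisson environment, \cite{cosco}. Tracy--Widom limits for certain non-solvable lattice polymers at weak disorder were obtained by Krishnan and Quastel \cite{k-q} and by Ransford \cite{ransford}. They compare with the log-gamma polymer, which has the same set of paths. We know of no such partner for $Z_{n,k}$. Instead we couple directly with the continuum polymer, with a polynomially small error per unit of continuum time. The idea of importing $F_2$ through a strong coupling comes from Bodineau and Martin \cite{b-m} and Baik and Suidan \cite{b-s}, who used it for last passage percolation in thin rectangles. The fractional moment bound of Section \ref{asymp} follows a method of Comets and Vargas \cite{c-v} and Lacoin \cite{lacoin}, and Theorem \ref{secondary}(i) is an analogue of Nakashima's theorem for lattice polymers \cite{nakashima}.

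\section{Increasing Subsequences as a Directed Polymer}
\label{polymer}

Below, $C$ and $c$ are positive constants that may change from line to line, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable.

\subsection{The Poisson model}
Let $\lambda>0$ be small, and let $\Pi$ be a Poisson process on $\R^2$ of intensity $1/\lambda$. Write $z<z'$ if both coordinates of $z'-z$ are positive. For $z<z'$, let $N_m(z,z')$ be the number of chains $z<z_1<\dots<z_{m-1}<z'$ with all $z_i\in\Pi$. Such a chain has $m$ steps. Put
\begin{equation}
f_m(x,y):=e^{-x-y}\frac{(xy)^{m-1}}{(m-1)!^2}\qquad(x,y>0),
\end{equation}
and $f_m=0$ elsewhere. This is the density after $m$ steps of a planar walk whose increments have independent standard exponential coordinates. If $z'-z=(x,y)$, then
\begin{equation}
\label{mean}
\E N_m(z,z')=\lambda^{1-m}e^{x+y}f_m(x,y).
\end{equation}
Stirling's formula gives $f_m(m,m)=(2\pi m)^{-1}(1+O(1/m))$. With $R=|z-(m,m)|/\sqrt m$, it also gives, for $m\ge2$,
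\begin{equation}
\label{fbound}
f_m(z)\le Cm^{-1}e^{-c\psi_m(z)},\qquad \psi_m(z):=\min(R^2,R\sqrt m).
\end{equation}

Define
\begin{equation}
V_m(z,z'):=\frac{N_m(z,z')}{\E N_m(z,z')},\qquad V_K:=V_K\big(0,(K,K)\big).
\end{equation}
Suppose $K=m_1+\dots+m_T$. Classifying chains by their positions after $m_1$, $m_1+m_2,\dots$ steps gives
\begin{equation}
\label{split}
V_K=\lambda^{T-1}\sum_{\bz\in\Pi^{T-1}}\pi(\bz)\prod_{l=1}^TV_{m_l}(z_{l-1},z_l),
\qquad
\pi(\bz):=\frac{\prod_{l}f_{m_l}(z_l-z_{l-1})}{f_K(K,K)}.
\end{equation}
Here $\bz=(z_1,\dots,z_{T-1})$, $z_0=0$ and $z_T=(K,K)$. The function $\pi$ is a probability density, and terms with $\pi(\bz)=0$ are omitted.

\begin{lemma}
\label{depoisson}
Suppose $k\to\infty$ and $k=o(\sqrt n)$, and put $K=k+1$. There are parameters $\lambda_\pm\sim k^2/n$ with $\lambda_\pm^2K/2=t(n,k)+o(1)$, and copies $V_K^\pm$ of $V_K$ at these parameters, such that with probability tending to one
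\begin{equation}
(1-o(1))V_K^-\le W_{n,k}\le(1+o(1))V_K^+.
\end{equation}
\end{lemma}

\begin{proof}
Take independent uniform points $X_1,X_2,\dots$ in $[0,K]^2$. The number of $k$-point chains among the first $n$ of them has the law of $Z_{n,k}$, and it is nondecreasing in $n$. Put $\ell=k^2/n$, $n_\pm=n\pm\ell^{-1/4}\sqrt n$ and $\lambda_\pm=K^2/n_\pm$. Poisson variables with means $n_-$ and $n_+$ lie below and above $n$, respectively, with probability tending to one. The mean numbers of chains in the two Poisson samples are
\[
n_\pm^k/k!^2=e^{O(\ell^{1/4})}\,\E Z_{n,k}.
\]
Finally, $\lambda_\pm^2K/2=K^5/2n_\pm^2=t+O(\ell^2)$.
\end{proof}

\subsection{Chaos expansions}
For $z=(x,y)$, define its time and space coordinates by
\begin{equation}
s(z):=\frac{x+y}2,\qquad u(z):=\frac{x-y}{\sqrt2},
\end{equation}
so that $dz=\sqrt2\,ds\,du$. Let $h(s,u):=2^{-1/2}p_s(u)$ for $s>0$, and $h=0$ otherwise. We also write $h(z)$ for $h(s(z),u(z))$.

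Let $\widetilde\Pi:=\sqrt\lambda\,(\Pi-\lambda^{-1}dz)$, and let $\xi$ be white noise for the measure $dz$. For a function $F$ supported on $s(z_1)<\dots<s(z_j)$, denote its $j$-fold integrals against $\widetilde\Pi$ and $\xi$ by $\J_j(F)$ and $\I_j(F)$. Given endpoints $z_0=z$ and $z_{j+1}=z'$, call $\Delta_i:=z_{i+1}-z_i$, $0\le i\le j$, the \emph{gaps}.

The count $N_m$ is an $(m-1)$-fold integral against $\Pi=\lambda^{-1}dz+\lambda^{-1/2}\widetilde\Pi$. Expanding it gives
\begin{equation}
\label{chaosP}
V_m(z,z')=\sum_{j=0}^{m-1}\lambda^{j/2}\J_j(\rho_j),\qquad
\rho_j:=\sum_{\substack{m_0+\dots+m_j=m\\ m_i\ge1}}\frac{\prod_{i=0}^jf_{m_i}(\Delta_i)}{f_m(z'-z)}.
\end{equation}
Its continuum counterpart is
\begin{equation}
\label{chaosG}
\V(z,z'):=\sum_{j\ge0}\lambda^{j/2}\I_j(\kappa_j),\qquad
\kappa_j:=\frac{\prod_{i=0}^jh(\Delta_i)}{h(z'-z)}.
\end{equation}
By Brownian scaling, $\V$ is the field (\ref{continuum}) read in the coordinates
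\begin{equation}
\label{units}
z\longmapsto\Big(\frac{\lambda^2}{2}s(z),\ \frac{\lambda}{\sqrt2}u(z)\Big).
\end{equation}
In particular, $\V(0,(K,K))$ has the law of $\W(\lambda^2K/2)$.

We now put $\Pi$ and $\xi$ on one probability space. Call the unit squares of the integer grid in the $(s,u)$ coordinates \emph{boxes}. In each box $B$, let $\Pi(B)$ be the quantile transform of $\xi(B)$, and place that many points in $B$ independently and uniformly. Different boxes are independent. The count $\Pi(B)$ is a sum of $\lfloor1/\lambda\rfloor$ i.i.d.\ Poisson variables of mean of order one. The Berry--Esseen theorem for transport distances \cite{bobkov} states that a standardized sum of $N$ i.i.d.\ variables with all moments is within $O(N^{-1/2})$ of a Gaussian in every $L^p$, under the quantile coupling. Hence
\begin{equation}
\label{boxcoupling}
\|\widetilde\Pi(B)-\xi(B)\|_p\le C_p\sqrt\lambda\qquad(p\ge2).
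\end{equation}
For a function $F$ of $j$ points, define
\begin{equation}
\|F\|_*^2:=\sum_{B_1,\dots,B_j}\ \sup_{B_1\times\dots\times B_j}|F|^2 .
\end{equation}

\begin{lemma}
\label{moments}
Let $p\ge2$ and $j\geq1$. Then
\begin{equation}
\|\I_j(F)\|_p\le C_p^j\|F\|_{L^2},\qquad \|\J_j(F)\|_p\le C_p^j\|F\|_*.
\end{equation}
If $F$ is constant on products of boxes, and vanishes unless the boxes lie in strictly increasing time strips, then
\begin{equation}
\|\J_j(F)-\I_j(F)\|_p\le C_p^j\sqrt\lambda\,\|F\|_*.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is Gaussian hypercontractivity. For the second, let $G$ be predictable with respect to the time $s$. Kunita's inequality \cite[Theorem 4.4.23]{applebaum} and Minkowski's inequality give
\[
\Big\|\int G\,d\widetilde\Pi\Big\|_p\le C_p\Big(\int\|G\|_p^2\,dz\Big)^{1/2}
+C_p\lambda^{\frac12-\frac1p}\Big(\int\|G\|_p^p\,dz\Big)^{1/p}.
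\]
Both terms are at most $C_p(\sum_B\sup_B\|G\|_p^2)^{1/2}$. Iterate this $j$ times.

For the third bound, telescope $\prod_i\widetilde\Pi(B_i)-\prod_i\xi(B_i)$ into $j$ products, each with one factor $\widetilde\Pi(B_i)-\xi(B_i)$. Suppose that each $\eta_B$ is centered and depends only on the box $B$, and that $G_B$ depends only on earlier time strips. Then Burkholder's and Minkowski's inequalities give
\[
\Big\|\sum_BG_B\eta_B\Big\|_p\le C_p\sup_B\|\eta_B\|_p\Big(\sum_B\|G_B\|_p^2\Big)^{1/2}.
\]
Iterate this for each of the $j$ products, and use (\ref{boxcoupling}).
\end{proof}

\subsection{One unit of continuum time}
By (\ref{units}), one unit of continuum time corresponds to $2\lambda^{-2}$ steps. On this scale the two models agree up to $O(\sqrt\lambda)$.

\begin{proposition}
\label{cell}
Fix $0<c_0<C_0$ and $p\ge2$. There is a constant $C$ such that, for small $\lambda$,
\begin{equation}
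\|V_m(z,z')-\V(z,z')\|_p\le C\sqrt\lambda
\end{equation}
whenever $c_0\le\lambda^2m\le C_0$ and $|z'-z-(m,m)|\le2\sqrt\lambda\,m$.
\end{proposition}

\begin{proof}
Write $z'-z=(X,Y)$ and put
\[
S=s(X,Y),\qquad \omega=u(X,Y)/S,\qquad a=m/X,\qquad b=m/Y.
\]
Then $a$, $b$ and $S/m$ are $1+O(\sqrt\lambda)$, and $\omega=O(\sqrt\lambda)$. For a gap $\Delta_i=(x_i,y_i)$, put
\[
s_i=s(\Delta_i),\qquad v_i=u(\Delta_i)-\omega s_i,\qquad\Delta_i^*=(ax_i,by_i).
\]
Thus $\sum s_i=S$, $\sum v_i=0$ and $\sum\Delta_i^*=(m,m)$. Direct calculation gives $\kappa_j=\prod_ih(s_i,v_i)/h(S,0)$, and
\begin{equation}
\label{boost}
u(\Delta_i^*)=\tfrac{a+b}2v_i,\qquad s(\Delta_i^*)=s_i(1+O(\sqrt\lambda))\ \text{ if }\Delta_i>0.
\end{equation}
The terms with $j=0$ in (\ref{chaosP}) and (\ref{chaosG}) both equal one. Assume $1\le j<m$ until the end of Step 3.

\smallskip
\emph{Step 1: summing over the numbers of steps.} For $w=(x,y)>0$, put $r=\sqrt{xy}$ and $D(w)=(\sqrt x-\sqrt y)^2=2(s(w)-r)$. Then
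\begin{equation}
g(w):=\sum_{l\ge1}f_l(w)=e^{-D(w)}\,e^{-2r}I_0(2r),
\end{equation}
where $I_0$ is the modified Bessel function. We set $g=0$ outside the quadrant.

Let $M(w)$ take the value $l$ with probability $f_l(w)/g(w)$. The probability generating function of $M(w)-1$ is $\vartheta\mapsto I_0(2r\sqrt\vartheta)/I_0(2r)$. It has genus zero and only negative zeros, so $M(w)-1$ is a sum of independent Bernoulli variables. Its mean is $rI_1(2r)/I_0(2r)=r+O(1)$. Its second moment is $r^2$, so its variance is $r/2+O(1)$.

When all gaps are positive, rescaling the two coordinates in (\ref{chaosP}) gives
\begin{equation}
\label{rho}
\rho_j=(ab)^j\,\frac{\prod_ig(\Delta_i^*)}{g(m,m)}\,Q,\qquad
Q:=\frac{\P\big(\sum_iM(\Delta_i^*)=m\big)}{\P\big(M(m,m)=m\big)},
\end{equation}
with independent variables in the numerator. Let $d=1+j+\sum_iD(\Delta_i^*)$. The sum in the numerator has mean $m+O(d)$ and variance $m/2+O(d)$. For any sum of independent Bernoulli variables with variance $\varsigma^2$, the point probabilities differ from the matching Gaussian density by at most $C/\varsigma^2$; see \cite{pitman}. The denominator of $Q$ is $(\pi m)^{-1/2}(1+O(1/m))$. It follows that
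\begin{equation}
\label{Q}
|Q-1|\le Cd/\sqrt m .
\end{equation}
Indeed, for $d\le\sqrt m$ this is the Gaussian approximation. For $\sqrt m\le d\le cm$ that approximation gives $Q\le C$. For $d\ge cm$ we use the trivial bound $Q\le C\sqrt m$.

\smallskip
\emph{Step 2: pointwise comparison.} We use the majorant
\[
H(s,v):=(s+3)^{-1/2}e^{-cv^2/(s+3)}\,\mathbf 1_{s\ge-2},
\]
and decrease $c$ finitely many times, independently of $j$. For a point $w$ with coordinates $(s,u)$ we have
\begin{equation}
\label{gh}
(1+D(w))\,g(w)\le CH(s,u),\qquad |g(w)-h(w)|\le Cs^{-1}H(s,u)\ \text{ if }s\ge1.
\end{equation}
The first bound follows from $e^{-2r}I_0(2r)\le C(1+r)^{-1/2}$, $1+s\le(1+r)(1+D)$ and $D\ge u^2/2s$. For the second, suppose first that $|u|\le s^{3/5}$. Use $r^2=s^2-u^2/2$, $D=u^2/2s+O(u^4/s^3)$ and
\[
e^{-2r}I_0(2r)=(4\pi r)^{-1/2}(1+O(1/r)).
\]
These give $g/h=1+O((1+u^2/s)^2/s)$. If $|u|>s^{3/5}$, then $g$ and $h$ are separately $O(s^{-1}H)$.

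Define a step function $\bar\kappa_j$ as follows. On a product of boxes, move $z_1,\dots,z_j$ to the centers of their boxes, keeping $z$ and $z'$ fixed, and let $(\bar s_i,\bar v_i)$ be the new values of $(s_i,v_i)$. Let $\bar\kappa_j$ be the value of $\kappa_j$ at the centers if every $\bar s_i\ge3$, and zero otherwise. Note that $|\bar s_i-s_i|\le1$ and $|\bar v_i-v_i|\le2$. If $\bar s_i\ge3$, then (\ref{boost}), (\ref{gh}) and the mean value theorem give
\[
|g(\Delta_i^*)-h(\bar s_i,\bar v_i)|+|h(s_i,v_i)-h(\bar s_i,\bar v_i)|
\le C\big(\sqrt\lambda+s_i^{-1/2}\big)H(s_i,v_i).
\]
When $\Delta_i$ is outside the quadrant, this holds because $g=0$ and $|v_i|\ge s_i$.

Now $g(m,m)/h(S,0)=1+O(\sqrt\lambda)$, $h(S,0)\asymp m^{-1/2}$, and $d\le(j+1)\prod_i(1+D(\Delta_i^*))$. Telescoping the products in (\ref{rho}), and using (\ref{Q}), we obtain
\begin{equation}
\label{pointwise}
|\rho_j-\bar\kappa_j|\le C^j\sqrt m\,\Big(\sqrt\lambda+\sum_i(s_i+3)^{-1/2}\Big)\prod_iH(s_i,v_i).
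\end{equation}
This also holds where some $\bar s_i<3$. There the bracket is bounded below, and $\rho_j\le C^j\sqrt m\prod_iH(s_i,v_i)$ by (\ref{Q}) and (\ref{gh}). The same argument bounds $|\kappa_j-\bar\kappa_j|$ by the right side of (\ref{pointwise}) on the set where all $s_i\ge1$. Also $\bar\kappa_j\le C^j\sqrt m\prod_iH(s_i,v_i)$ everywhere.

\smallskip
\emph{Step 3: norms.} We claim that, for each $l$,
\begin{equation}
\label{integrals}
\lambda^jm\int\prod_iH(s_i,v_i)^2\le\frac{C^j}{\sqrt{j!}},\qquad
\lambda^jm\int\frac{\prod_iH(s_i,v_i)^2}{s_l+3}\le\frac{C^j\lambda}{\sqrt{j!}},
\end{equation}
where the integrals are over $z_1,\dots,z_j$. Put $\sigma_i=s_i+3\ge1$ and $\Sigma=\sum\sigma_i\asymp m$. Each $H^2$ is $C\sigma_i^{-1/2}$ times a Gaussian density in $v_i$ with variance proportional to $\sigma_i$. So the integration over the $v_i$ leaves at most $C^jm^{-1/2}\prod_i\sigma_i^{-1/2}$. Dirichlet's formula bounds the integral of $\prod_i\sigma_i^{-1/2}$ by $C^j\Sigma^{(j-1)/2}/\Gamma(\frac{j+1}2)$. Since $\lambda\sqrt m\asymp1$, the first estimate follows.

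For the second, the region $\sigma_l\ge\Sigma/2$ gains a factor $2/\Sigma$. In the remaining region, apply Dirichlet's formula to the other $j$ variables, whose sum is of order $m$, and use $\int_1^\infty\sigma_l^{-3/2}d\sigma_l<\infty$. This gains a factor $m^{-1/2}\asymp\lambda$, and proves (\ref{integrals}).

The same calculation applies to $\kappa_j^2$, because $h(s,v)^2=Cs^{-1/2}p_{s/2}(v)$. It gives $\lambda^j\|\kappa_j\|_{L^2}^2\le C^j/\sqrt{j!}$ for every $j\geq1$. It gives an additional factor $\lambda$ on the set where some $s_i<1$, since $\int_0^1s^{-1/2}ds<\infty$. On that set $\bar\kappa_j=0$.

Both $\rho_j$ and $\bar\kappa_j$ vanish unless all $s_i>0$. Moving the points within their boxes from such a configuration affects the majorants above only through a factor $C^j$ and a decrease of $c$. So (\ref{integrals}) also controls the norms $\|\cdot\|_*$, and we have
\begin{equation}
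\label{norms}
\|\rho_j-\bar\kappa_j\|_*+\|\kappa_j-\bar\kappa_j\|_{L^2}+\sqrt\lambda\,\|\bar\kappa_j\|_*
\le\frac{C^j\sqrt\lambda}{\lambda^{j/2}(j!)^{1/4}}.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} For $1\le j<m$, write
\[
\J_j(\rho_j)-\I_j(\kappa_j)=\J_j(\rho_j-\bar\kappa_j)+\big(\J_j(\bar\kappa_j)-\I_j(\bar\kappa_j)\big)+\I_j(\bar\kappa_j-\kappa_j).
\]
Lemma \ref{moments} and (\ref{norms}) give
\[
\|V_m-\V\|_p\le\sqrt\lambda\sum_{j\ge1}\frac{C^j}{(j!)^{1/4}}+\sum_{j\ge m}\frac{C^j}{(j!)^{1/4}}\le C\sqrt\lambda.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}
\label{proofMain}

We now join many units of time together. Say that an event holds \emph{with overwhelming probability} if it fails with probability $O(\lambda^A)$ for every $A$, uniformly over the stated range of the other parameters. This property is preserved by intersections of $\lambda^{-C}$ such events.

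\begin{proposition}
\label{coupling}
Fix $t_0>0$ and $0<\eps<1/8$. Put $t=\lambda^2K/2$, and suppose that $t_0\le t\le\lambda^{-3/4}$. Then, with overwhelming probability,
\begin{equation}
\big|\log V_K-\log\V(0,(K,K))\big|\le C(1+t)\lambda^{1/2-\eps}.
\end{equation}
\end{proposition}

\begin{proof}
Let $T=\lceil t\rceil$, and write $K=m_1+\dots+m_T$ with parts as equal as possible. Then $m_l\asymp\lambda^{-2}$. For $m\in\{m_1,\dots,m_T\}$, call a pair $z,z'\in[0,K]^2$ \emph{admissible} if $|z'-z-(m,m)|\le\sqrt\lambda\,m$.

\smallskip
\emph{Step 1: a good event.} With overwhelming probability, the following two statements hold.
\begin{enumerate}
\item[(a)] Every box $B$ that meets $[0,K]^2$ has $\lambda\Pi(B)=|B|(1+O(\lambda^{1/2-\eps}))$.
\item[(b)] For every admissible pair $z,z'$, and all $w,w'$ with $|w-z|\le2$ and $|w'-z'|\le2$,
\[
V_m(z,z')=\V(w,w')\big(1+O(\lambda^{1/2-\eps})\big).
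\]
\end{enumerate}

Statement (a) is Poisson concentration. For (b), consider first a pair of points of the grid $\lambda\Z^2$ that lies within distance $1$ of an admissible pair. There are at most $\lambda^{-C}$ such pairs. For each of them, three bounds hold with overwhelming probability:
\begin{itemize}
\item $|V_m-\V|\le\lambda^{(1-\eps)/2}$, by Proposition \ref{cell} with large $p$;
\item $\V\ge\lambda^{\eps/2}$, by (P3) and the invariances in (P1);
\item $\V$ changes by at most $\lambda^{(1-\eps)/2}$ when its arguments move by at most $4$.
\end{itemize}
To see the last bound, apply a translation, the shear $u\mapsto u-\omega s$ from the proof of Proposition \ref{cell}, and the scaling (\ref{units}). The pair becomes $(0,0;\tau,0)$ with $\tau\asymp1$, and the displacements have size $O(\lambda)$ in the distance of (P1). Now use (P1) with $\alpha=1/2-\eps/4$.

An arbitrary admissible rectangle lies between two grid rectangles whose corners are within $2\lambda$ of its own. The count $N_m$ is monotone under inclusion of rectangles. By (\ref{mean}), the three means differ by factors $(1+O(\lambda/m))^{2m}=1+O(\lambda)$. This proves (b).

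\smallskip
\emph{Step 2: a Gaussian version of $\pi$.} Put
\[
q_m(z):=p_{m/2}(s(z)-m)\,h(z),\qquad
\pi'(\bz):=\frac{\prod_lq_{m_l}(z_l-z_{l-1})}{q_K(K,K)}.
\]
The density $\pi'$ has the following description. Choose time increments $s_l$ as independent Gaussians of mean $m_l$ and variance $m_l/2$, conditioned to have sum $K$. Discard the outcome unless all are positive. Then read off the space coordinates from a Brownian bridge of duration $K$.

For fixed times, the Chapman--Kolmogorov identity performs the space integrals. Therefore
\begin{equation}
\label{CK}
\int\pi'(\bz)\prod_l\V(z_{l-1},z_l)\,d\bz=\V(0,(K,K))\int\pi'(\bz)\,d\bz .
\end{equation}
We also have $|z-(m,m)|^2=2(s(z)-m)^2+u(z)^2$. If $R=|z-(m,m)|/\sqrt m\le\sqrt m/2$ and $|w-z|\le4$, then Stirling's formula and Taylor expansion give
\begin{equation}
\label{stirling}
f_m(z)=q_m(w)\exp O\big((1+R^3)/\sqrt m\big).
\end{equation}

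\smallskip
\emph{Step 3: the main contribution.} Set
\[
L:=T\lambda^{-\eps}\le2\lambda^{-7/8},\qquad
\mathcal E(\bz):=\sum_{l=1}^T\frac{|z_l-z_{l-1}-(m_l,m_l)|^2}{m_l}.
\]
Let $\Omega$ be the union of those products of $T-1$ boxes that meet $\{\mathcal E\le L\}$. On $\Omega$ we have $\mathcal E\le2L$, so every pair $z_{l-1},z_l$ is admissible.

Let $V^\Omega$ and $\V^\Omega$ be the contributions of $\Omega$ to (\ref{split}) and to the left side of (\ref{CK}). We compare them on one product of boxes at a time. Statement (a) compares the number of Poisson tuples with the volume. Statement (b) compares the factors $V_{m_l}$ with $\V$. Formula (\ref{stirling}) compares $\pi$ with $\pi'$, with total logarithmic error $O(\lambda T+\lambda L^{3/2})$. Since $\lambda L^{1/2}=O(\sqrt\lambda)$, we obtain, on the good event,
\begin{equation}
\label{tame}
V^\Omega=\V^\Omega\exp O\big(T\lambda^{1/2-\eps}\big).
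\end{equation}

\smallskip
\emph{Step 4: the remainder.} The open rectangles between successive points of $\bz$ are disjoint. By the Mecke formula and independence, the contributions of $\Omega^c$ to (\ref{split}) and to the left side of (\ref{CK}) have expectations $\pi(\Omega^c)$ and $\pi'(\Omega^c)$.

On $\Omega^c$ we have $\mathcal E>L$. Since $L\le m_l$, this implies $\sum_l\psi_{m_l}(z_l-z_{l-1})\ge L$. Then (\ref{fbound}) gives
\[
\pi(\Omega^c)\le C^TKe^{-cL/2}\le e^{-c'L}.
\]
In the description of $\pi'$, the sum $A_1=\sum_l2(s_l-m_l)^2/m_l$ is chi-squared with $T-1$ degrees of freedom. Given positive time increments, so is $A_2=\sum_lu_l^2/s_l$, where $u_l$ are the space increments. If $A_1\le L/4$, then $m_l/2\le s_l\le3m_l/2$. If also $A_2\le L/2$, then $\mathcal E\le L$. Hence $\pi'(\Omega)\ge1-e^{-c'L}$.

By Markov's inequality, there is $c_1>0$ such that both contributions of $\Omega^c$ are at most $e^{-c_1L}$ with overwhelming probability. By (P3), $\V(0,(K,K))\ge e^{-c_1L/2}$ with overwhelming probability. So (\ref{CK}) gives
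\[
\V^\Omega=\V(0,(K,K))\big(1+O(e^{-cL})\big).
\]
The exponent in (\ref{tame}) is $o(L)$, so likewise $V_K=V^\Omega(1+O(e^{-cL}))$. Together with (\ref{tame}), this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{depoisson}, it suffices to prove the same limit laws for $V_K$, where $\lambda\sim k^2/n$ and $\lambda^2K/2=t(n,k)+o(1)$.

In case (i), $\lambda\to0$ and the error in Proposition \ref{coupling} tends to zero. The law of $\W(t)$ is continuous in $t$ by (P1), and the claim follows.

In case (ii),
\[
t^{2/3}\lambda^{1/2}\asymp k^{13/3}n^{-11/6}\le n^{-13\eps/3}.
\]
Thus $t\le\lambda^{-3/4}$ for large $n$. Apply Proposition \ref{coupling} with the exponent $\min(\eps,1/9)$. Since $1/\lambda\le n$, the error is $o(t^{1/3})$. The claim follows from (P2), because $t/24=k^5/48n^2$ and $t/2=k^5/4n^2$.
\end{proof}

\section{Asymptotics}
\label{asymp}

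To reach longer subsequences, we cut them into blocks to which Proposition \ref{coupling} applies. In this section $t=\lambda^2K/2$, and $\delta\in(0,1/400)$ is fixed.

Rescaling the two axes shows that $V_m(0,(x,y))$ at parameter $\lambda$ has the law of $V_m$ at parameter $\lambda m^2/xy$. Suppose $m\asymp\lambda^{-5/2}$, so that $\tau:=\lambda^2m/2\asymp\lambda^{-1/2}$. Call $(x,y)$ \emph{central} if $|x-m|\le\delta m$ and $|y-m|\le\delta m$. For central $(x,y)$ the rescaling changes $\tau$ by at most $6\delta\tau$. Proposition \ref{coupling} and (P3) therefore give, with overwhelming probability,
\begin{equation}
\label{block}
\Big|\log V_m(0,(x,y))+\frac\tau{24}\Big|\le\delta\tau .
\end{equation}

Assume now that $t\ge\lambda^{-1/2}$. Let $T=\lfloor t\lambda^{1/2}\rfloor$, and write $K=m_1+\dots+m_T$ with parts as equal as possible. Then $\tau_l:=\lambda^2m_l/2\asymp\lambda^{-1/2}$ and $\sum_l\tau_l=t$.

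\begin{proposition}
\label{fractional}
Put $\theta=\delta^{-1}\lambda^{1/2}\log(1/\lambda)$. For all sufficiently small $\lambda$ and all $K$ with $t\ge\lambda^{-1/2}$,
\begin{equation}
\E V_K^\theta\le\exp\big(-\theta t(\tfrac1{24}-8\delta)\big).
\end{equation}
\end{proposition}

\begin{proof}
We first show that, for $m=m_l$, $\tau=\tau_l$ and every $z>0$,
\begin{equation}
\label{blockmoment}
f_m(z)^\theta\,\E V_m(0,z)^\theta\le2e^{-\theta\tau(1/24-\delta)}f_m(z)^{\theta/2}.
\end{equation}
Let $z$ be central. By H\"older's inequality and $\E V_m=1$, the event on which (\ref{block}) fails contributes $O(\lambda^A)$ to $\E V_m^\theta$, for every $A$. Since $\theta\tau=O(\delta^{-1}\log(1/\lambda))$ and $f_m\le1$, this proves (\ref{blockmoment}). If $z$ is not central, use $\E V_m^\theta\le1$ together with
\[
f_m(z)^{\theta/2}\le e^{-c\theta\delta^2m}\le e^{-\theta\tau},
\]
which follows from (\ref{fbound}). That estimate also gives
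\[
\int f_m^{\theta/2}\,dz\le C(m/\theta+\theta^{-2})\le\lambda^{-4}.
\]

Apply $(\sum a_i)^\theta\le\sum a_i^\theta$ to (\ref{split}), and take expectations with the Mecke formula. Integrate over the first $T-1$ increments, and bound the last factor $f_{m_T}^{\theta/2}$ by one. This gives
\[
\E V_K^\theta\le(7K)^\theta\,(2\lambda^{-5})^T\,e^{-\theta t(1/24-\delta)}.
\]
Here $T\log(2\lambda^{-5})\le6\delta\theta t$. Also $\log(7K)\le\delta t$, because $K\le2t^5$ and $t$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{secondary}]
(i) By Lemma \ref{depoisson}, it suffices to show that $t^{-1}\log V_K\to-1/24$ in probability as $\lambda\to0$ and $t\to\infty$. For $t\le\lambda^{-1/2}$ this follows from Proposition \ref{coupling} and (P2). So assume $t\ge\lambda^{-1/2}$. Proposition \ref{fractional} and Markov's inequality give
\[
\P\big(\log V_K\ge-t(\tfrac1{24}-9\delta)\big)\le e^{-\delta\theta t}\le\lambda .
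\]

For the lower bound, place squares of sides $m_1,\dots,m_T$ corner to corner along the diagonal of $[0,K]^2$. Call the $l$th square \emph{good} if its normalized numbers of chains with $m_l-1$, $m_l$ and $m_l+1$ points all exceed $e^{-\tau_l(1/24+2\delta)}$, and \emph{bad} otherwise. By (\ref{block}), each square is good with overwhelming probability. By Markov's inequality, at most $T\lambda^{10}$ squares are bad, with probability tending to one. Their total side length $b$ is then at most $T/2$, which is at most the number of good squares.

We can therefore choose $k_l\in\{m_l-1,m_l,m_l+1\}$ for the good squares so that $\sum k_l=K-1$. Concatenating chains with $k_l$ points from these squares produces distinct chains with $K-1$ points. By (\ref{mean}),
\[
V_K\ge\frac{e^{-2b}}{f_K(K,K)}\prod_{l\text{ good}}f_{k_l+1}(m_l,m_l)\,e^{-\tau_l(1/24+2\delta)}.
\]
Now $f_K(K,K)\le1$, $f_{k_l+1}(m_l,m_l)\ge c/m_l$, and $T\log(1/\lambda)=o(t)$. Hence $\log V_K\ge-t(1/24+3\delta)$. Since $\delta$ is arbitrary, (i) follows.

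\smallskip
(ii) Realize all the $W_{n,k}$ using one sequence of independent uniform points. Then $W_{n,k}$ is $k!$ times the fraction of $k$-subsets of the first $n$ points that form chains. For $N\ge n$, its conditional expectation given the unordered set of the first $N$ points is $W_{N,k}$. By Jensen's inequality, $\E W_{n,k}^\theta$ is nondecreasing in $n$ for $0<\theta<1$.

Fix $\delta$, and fix $\lambda\le\min(x^2,1/2)$ small enough for Proposition \ref{fractional}. Put $K=k+1$. The number $N$ of Poisson points in $[0,K]^2$ has mean $n'=K^2/\lambda\ge n$. For large $n$, the event $N\ge n'$ has probability at least $1/3$. On this event,
\[
V_K=W_{N,k}\,\frac{N(N-1)\cdots(N-k+1)}{(n')^k}\ge(1-\lambda)W_{N,k}.
\]
Consequently
\[
\E W_{n,k}^\theta\le6\,\E V_K^\theta\le6e^{-\theta\lambda^2k/96}
\]
for large $n$. Markov's inequality gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{threshold}]
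Passing to subsequences, we may assume that $t(n,k)$ and $k/\sqrt n$ converge in $[0,\infty]$. If $t\to0$, then $W_{n,k}\to1$ by Pinsky's theorem \cite{pinsky1}. If $t\to t_0\in(0,\infty)$, the limit $\W(t_0)$ is positive and not constant. If $t\to\infty$, then $W_{n,k}\to0$ by one of the two parts of Theorem \ref{secondary}. This proves the first assertion.

For the second, let $Y$ be a Poisson variable of mean $\sqrt n$. Then
\[
\E Z_{n,k}\le\frac{n^k}{k!^2}=e^{2\sqrt n}\,\P(Y=k)^2 .
\]
So the lengths $k\notin[\sqrt n/2,2\sqrt n]$ contribute at most $e^{(2-c)\sqrt n}$ to $\E\sum_kZ_{n,k}$. For the remaining lengths, apply Theorem \ref{secondary}(ii) with $x=1/2$ and take a union bound. We conclude that, for some $c'>0$,
\begin{equation}
\sum_{k=1}^nZ_{n,k}\le e^{(2-c')\sqrt n}
\end{equation}
with probability tending to one.
\end{proof}

\end{document}
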